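\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\def\RR{{\mathbb R}}
\def\Sn{{\mathbb S}^n}
\def\eps{\varepsilon}
\def\dist{{\rm dist}}
\def\Crit{{\rm Crit}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the $\sigma_k$-Nirenberg problem\\ for generic curvature functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of prescribing the $\sigma_k$-curvature on $\Sn$ for $2\le k<n/2$, with no assumption of symmetry, flatness or bounded volume. We prove that the solution set is generically finite if and only if $n\le 2k+4$. For all $n>2k$ we give a necessary and sufficient condition for solvability along generic perturbations of a constant. We also show that every smooth positive function can be prescribed after composition with a diffeomorphism.
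\end{abstract}

\tableofcontents

\section{Introduction}

Nirenberg's problem is to decide which functions on the round sphere $(\Sn,g_0)$ are the Gauss or scalar curvature of a conformal metric. Most of what is known about it rests on the analysis of blow-up. For $n\le3$ we refer to Chang and Yang \cite{CY87}, Bahri and Coron \cite{BC}, Chang, Gursky and Yang \cite{CGY} and Schoen and Zhang \cite{SZ}, and for $n\ge4$ to Li \cite{Li95,Li96} and Chen and Lin \cite{CL98,CL99,CL01}.

Our subject is the fully nonlinear form of the problem. Let $n\ge3$ and let
\[
A_g=\frac1{n-2}\Big({\rm Ric}_g-\frac{R_g}{2(n-1)}g\Big)
\]
be the Schouten tensor of $g$, with eigenvalues $\lambda(A_g)$. Write $\sigma_k$ for the $k$-th elementary symmetric function and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We call $g$ \emph{admissible} if $\lambda(A_g)\in\Gamma_k$, and \emph{weakly admissible} if $\lambda(A_g)\in\bar\Gamma_k$. Given $K$ in the set $C^\infty_+$ of smooth positive functions on $\Sn$, we look for a metric $g=u^2g_0$ with
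\begin{equation}\label{eq}
K_g:=2^k\binom nk^{-1}\sigma_k(\lambda(A_g))=K,\qquad \lambda(A_g)\in\Gamma_k\quad\text{on }\Sn .
\end{equation}
The normalization gives $K_{g_0}=1$.

For $k\ge n/2$, Li, Nguyen and Wang \cite{LNW} proved that the solution set is compact whenever $|\nabla K|+|\Delta K|>0$, and obtained solutions by computing its degree. The case $n=4$, $k=2$ is due to Chang, Han and Yang \cite{CHY11}. For $2\le k<n/2$, Li, Nguyen and Wang \cite{LNW2} treated axisymmetric solutions and left the general compactness problem open.

We settle this problem for generic $K$.

\begin{theorem}\label{T1}
Let $n\ge3$ and $2\le k\le n$.
\begin{enumerate}[(a)]
\item If $n\le 2k+4$, then \eqref{eq} has at most finitely many solutions for every $K$ in an open and dense subset of $C^\infty_+$.
\item If $n\ge 2k+5$, then \eqref{eq} has solutions of arbitrarily large volume for every $K$ in a subset of $C^\infty_+$ which is open in the $C^2$ topology and dense in the $C^{1,\beta}$ topology for all $\beta<1$.
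\end{enumerate}
\end{theorem}

We next determine which functions near a constant can be prescribed. We use the generic condition
\begin{equation}\label{nd}
\det\nabla^2K\ne0\quad\text{and}\quad\Delta K\ne0\qquad\text{at every critical point of }K .
\end{equation}
Let $\Crit(K)$ be the critical set of $K$, and $\Crit_-(K)$ its subset where $\Delta K<0$. The averages of $K$ with respect to the round conformal metrics define a function on the open unit ball of $\RR^{n+1}$,
\[
h_K(\xi)=\frac1{|\Sn|}\int_{\Sn}\Big(\frac{1-|\xi|^2}{|x-\xi|^2}\Big)^nK(x)\,dv_{g_0}(x).
\]

\begin{theorem}\label{T2}
Let $2\le k<n/2$. Suppose that $\hat K\in C^\infty(\Sn)$ satisfies \eqref{nd} and that all critical points of $h_{\hat K}$ are non-degenerate. There is $\eps_0>0$ such that, for $0<\eps<\eps_0$, problem \eqref{eq} with $K=1+\eps\hat K$ has a solution if and only if at least one of the following holds:
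\begin{enumerate}[(i)]
\item $h_{\hat K}$ has a critical point;
\item $n\ge2k+3$ and $\Crit_-(\hat K)$ has at least two points.
\end{enumerate}
If $n\ge2k+5$, the problem has either no solution or infinitely many.
\end{theorem}

Both theorems depend on the following a priori estimates, in which $K$ need not be close to a constant.

\begin{theorem}\label{T3}
Let $2\le k<n/2$ and let $K\in C^\infty_+$ satisfy \eqref{nd}. Every solution of \eqref{eq} satisfies
\[
u(x)\le \frac{C(n,k,K)}{\dist(x,\Crit(K))}.
\]
Moreover, $\|\ln u\|_{C^2(\Sn)}$ is bounded in terms of $n,k,K$ if $n-2k\in\{1,3\}$, and in terms of $n,k,K$ and an upper bound for the volume if $n-2k\ge5$.
\end{theorem}

The obstructions disappear if the conformal class is fixed only up to diffeomorphism.

\begin{theorem}\label{T4}
Let $2\le k<n/2$. For every $K\in C^\infty_+$ there is a diffeomorphism $\psi$ of $\Sn$ such that \eqref{eq} is solvable for $K\circ\psi$.
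\end{theorem}

\begin{remark}
When $n-2k\in\{2,4\}$, blow-up forces an identity which fails for generic $K$; see Proposition \ref{P:alt}. Condition (ii) of Theorem \ref{T2} does not give existence far from constants; see \cite[Theorem 1.4]{LNW2}. All our proofs also apply to $k=1$.
\end{remark}

Let us describe the closest earlier work. The solutions in Theorem \ref{T1}(b) are towers of bubbles. Axisymmetric towers of unbounded volume, and the exponents which govern them, were found by Chen and Lin \cite{CL99} for $k=1$ and in \cite{LNW2} for $k\ge2$, by ODE methods. For $k=1$, blow-up analysis without symmetry in this regime was developed in \cite{CL98,CL01} by moving planes. Also for $k=1$, condition (i) goes back to Chang and Yang \cite{CY91}, and existence under conditions like (ii) is due to Cao, Noussair and Yan \cite{CNY} and to Malchiodi and Mayer \cite{MM}. Wei and Yan \cite{WY} obtained infinitely many solutions for symmetric $K$ with non-isolated critical points, and Premoselli \cite{Pr} constructed finite towers for Yamabe-type equations in dimensions $n\ge7$. Theorem \ref{T4} for $k=1$ is a result of Kazdan and Warner \cite{KW}.

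As in \cite{Li95,LNW}, our estimates come from the Kazdan--Warner identity. The difficulty for $2\le k<n/2$ is that there may be arbitrarily many bubbles, and that they interact through necks on which the equation becomes degenerate and remains nonlinear. We use three ingredients to deal with this. Put
\[
d=n-2k,\qquad \nu=\frac d{2k},\qquad p=1+\frac2\nu .
\]
We denote by $u$ the conformal factor of $g$ either on the sphere, $g=u^2g_0$, or in a stereographic chart, $g=u^2|dy|^2$. In both cases we set
\[
z=u^\nu,\qquad G(z)=K_g^{1/k}z^p ,
\]
and we call $z$ (weakly) admissible if $g$ is. The operator $G$ is homogeneous of degree one. The first ingredient is a superposition principle.

\begin{lemma}\label{L:sum}
Let $k<n/2$. If $z_1$ and $z_2$ are weakly admissible, then so is $z_1+z_2$, and $G(z_1+z_2)\ge G(z_1)+G(z_2)$.
\end{lemma}

The variable $z$ is the one in the B\^ocher theorem of Li and Nguyen \cite{LN14}; a related convexity in the variable $1/u$ appears in \cite[Appendix A]{LNW}. The second ingredient, Lemma \ref{L:neck}, identifies the Pohozaev flux through a neck with a total $k$-Hessian measure, and so gives it a strict sign. It is close in spirit to the positivity of the Gauss--Bonnet--Chern mass of conformally flat metrics \cite{GWW}. The third is a gluing argument by degree theory. It linearizes the equation only at the round metric, and is uniform in the number of bubbles.

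In Section \ref{S:cpt} we prove Theorems \ref{T3} and \ref{T1}(a), assuming three local lemmas. These are established in Sections \ref{S:max} and \ref{S:neck}. Section \ref{S:ex} constructs solutions and completes the proofs of Theorems \ref{T1}, \ref{T2} and \ref{T4}. Lemma \ref{L:sum} is proved in the appendix.

\section{A compactness result}\label{S:cpt}

Unless stated otherwise, $d\ge1$. We pass to subsequences freely and often omit the index $i$. For positive sequences, $a\ll b$ means $a/b\to0$, and $a\approx b$ means that $a/b$ and $b/a$ are bounded. Let $U(y)=2/(1+|y|^2)$. A \emph{bubble} is a function $\delta^{-1}U((y-c)/\delta)$, with center $c$ and scale $\delta$.

\subsection{Preliminaries}

We use four known results.

\medskip\noindent\emph{Local estimates} \cite{Chen,GW}. Let $z\in C^4(B_2)$ be admissible with $G(z)=zf(y,\ln z)$. If $f$ and its first two derivatives are bounded along the graph of $\ln z$, then $\nabla\ln z$ and $\nabla^2\ln z$ are bounded in $B_1$. If $f$ also has a positive lower bound, the Evans--Krylov theorem gives $C^{2,\beta}$ estimates. In particular, a solution of \eqref{eq} with $u\le C/r$ on a ball of radius $2r$ satisfies the Harnack inequality on the concentric ball of radius $r$.

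\medskip\noindent\emph{Classification}. An admissible solution of $K_g=1$ on $\RR^n$ is a bubble \cite{LL}. An admissible solution on $\RR^n\setminus\{0\}$ either extends to $\RR^n$ or is radial \cite[Theorem 1.2]{Li06}. In the radial case let $V=ru$. Then $H=V^d(1-(rV'/V)^2)^k-V^n$ is a non-negative constant, which vanishes only for bubbles \cite{CHY05}. In particular $ru\le1$.

\medskip\noindent\emph{The Kazdan--Warner identity} \cite{Han,Via}. Let $T_l$ denote the $l$-th Newton tensor and $E=T_k-\frac{n-k}n\sigma_kI$. For a conformal vector field $X$ and a smooth function $\chi$, define the flux
\[
\cF(X,\chi)=c_{n,k}\int\langle E(A_g)X,\nabla\chi\rangle_g\,dv_g,\qquad c_{n,k}=\frac{2^kn}{(n-k)\binom nk}.
\]
The tensor $E(A_g)$ is trace-free with divergence $-\frac{n-k}n\,d\sigma_k$. So for a conformal metric on $\Sn$,
\begin{equation}\label{KW}
\cF(X,\chi)=\int_{\Sn}\chi\,X(K_g)\,dv_g .
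\end{equation}
Fix a radial cut-off $\chi$ supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Put $\chi_\rho=\chi(\cdot/\rho)$ and $X_0=y\cdot\nabla$. For the radial solutions above, $\cF(X_0,\chi_\rho)=-|\mathbb S^{n-1}|H$.

\medskip\noindent\emph{Hessian measures} \cite{TW}. A $k$-convex function $W$ has non-negative measures $\mu_l[W]$, $l\le k$, which extend $\sigma_l(\nabla^2W)\,dy$ and are weakly continuous under $L^1_{loc}$ convergence. We write $M(W)=\mu_k[W](\RR^n)$.

\medskip
We also use two comparison statements, which are checked in the appendix. Let $z$ be admissible.
\begin{enumerate}[(C1)]
\item If $\Psi$ is weakly admissible, then $K_g^{1/k}u^2=G(z)/z\ge G(\Psi)/\Psi$ at every local maximum of $z/\Psi$.
\item If $A,B\ge0$ are not both zero, $z/(A|y-y_0|^{-2\nu}+B)$ has no local minimum at a point where the denominator is smooth.
\end{enumerate}
For a metric on $\Sn$ and $B=0$, (C2) applies also at infinity. Hence for such metrics
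\begin{equation}\label{low}
u(y)\ge\Big(\min_{\partial B_r(y_0)}u\Big)\min\Big\{1,\frac{r^2}{|y-y_0|^2}\Big\}\qquad\text{in }\RR^n .
\end{equation}

The next three lemmas are proved in Sections \ref{S:max} and \ref{S:neck}.

\begin{lemma}[Optimal decay]\label{L:ann}
For each $C_0$ there are $\eta_0,C>0$ with the following property. Let $z$ be admissible on $\{a\le|y|\le b\}$, with $G(z)\le C_0z^p$ and $|y|u\le\eta\le\eta_0$. Then
\[
z(y)\le(1+C\eta)\Big[\Big(\frac a{|y|}\Big)^{2\nu}\max_{\partial B_a}z+\max_{\partial B_b}z\Big].
\]
If the hypotheses hold on $\{0<|y|\le b\}$, the first term can be omitted.
\end{lemma}

Suppose for instance that $\sup|y|u\to0$ on the annulus, that $|y|^2u/\alpha\to1$ on $\partial B_a$ and $u/\bar u\to1$ on $\partial B_b$, and that $a\ll(\alpha/\bar u)^{1/2}\ll b$. Then Lemma \ref{L:ann} and (C2) give
\begin{equation}\label{exact}
z=(1+o(1))\big(\alpha^\nu|y|^{-2\nu}+\bar u^\nu\big)\qquad\text{uniformly on }\{a\le|y|\le b\}.
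\end{equation}

\begin{lemma}[Removable singularities]\label{L:rem}
Let $z\in C^4(B_1\setminus\{0\})$ be admissible, with $C_0^{-1}\le z\le C_0$ and $G(z)=F(y,z)$. Assume that $F\ge C_0^{-1}$ and $\|F\|_{C^2}\le C_0$ on $B_1\times[C_0^{-1},C_0]$. Then $\|z\|_{C^{2,\beta}(B_{1/2})}\le C$, where $\beta,C>0$ depend only on $n$ and $C_0$.
\end{lemma}

\begin{lemma}[Flux through a neck]\label{L:neck}
Consider a sequence of admissible $C^4$ conformal metrics on $\Sn$ and numbers $\alpha\ll a\ll\rho$. Assume that $|y|^2u/\alpha\to1$ uniformly on $\partial B_a$, and that
\[
|y|^2u\le C\alpha,\qquad|\ln K_g|+|y||\nabla K_g|+|y|^2|\nabla^2K_g|\le C\qquad\text{for }a\le|y|\le\rho .
\]
Then a subsequence of the functions
\begin{equation}\label{W}
W_i(Y)=\frac{\alpha}{|y|^2u(y)},\qquad y=\frac{\rho Y}{|Y|^2},
\end{equation}
converges in $L^1_{loc}(\RR^n)$ to a $k$-convex function $W$ with $0\le W\le1$ and $W\to1$ at infinity. The mass $M(W)$ is finite, and is positive unless $W\equiv1$. With $\gamma=(n-k)c_{n,k}$, and for all conformal fields $X$,
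\begin{equation}\label{flux}
\cF(X_0,\chi_\rho)=-(\gamma M(W)+o(1))\Big(\frac\alpha\rho\Big)^d,\qquad
|\cF(X,\chi_\rho)|\le\frac C\rho\Big(\frac\alpha\rho\Big)^d\sup_{B_\rho}|X| .
\end{equation}
If $W\ge W'$ are two continuous limits of this kind, then $M(W)\le M(W')$.
\end{lemma}

In the situation of \eqref{exact}, the choice $\rho=(\alpha/\bar u)^{1/2}$ gives $W=W_*:=(1+|Y|^{-2\nu})^{-1/\nu}$.

\subsection{Location of the bubbles}

In this subsection and the next, $\hat K_i\to\hat K$ in $C^3(\Sn)$, where $\hat K$ satisfies \eqref{nd}. The metrics $u_i^2g_0$ solve \eqref{eq} with $K=K_i$, and one of the following holds:
\[
\text{(H1)}\quad \eps_i=1,\ K_i=\hat K_i,\ \hat K>0;\qquad\qquad
\text{(H2)}\quad \eps_i\to0^+,\ K_i=1+\eps_i\hat K_i .
\]
Thus $\nabla K_i=\eps_i\nabla\hat K_i$. Let $K_\infty=\lim K_i$ and $\cC_i=\Crit(\hat K_i)$. By \eqref{nd}, $|\nabla\hat K_i|\approx\dist(\cdot,\cC_i)$.

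\begin{proposition}\label{P:loc}
If $u_i(x_i)\to\infty$, then $\limsup K_i(x_i)^{\frac1{2k}}u_i(x_i)\,\dist(x_i,\cC_i)\le1$. In particular, $u_i\le C/\dist(\cdot,\cC_i)$.
\end{proposition}

\begin{proof}
Suppose not. Then for some $L>1$, the maximum of $u_i$ on the set $\{K_i^{1/2k}u_i\,\dist(\cdot,\cC_i)\ge L\}$ tends to infinity. Let it be attained at $x_i\to x_\infty$. After scaling we may assume $K_\infty(x_\infty)=1$.

\medskip\noindent{\it Step 1: A bubble which is not centered at a critical point.}
By the choice of $x_i$, we have $u_i\le\max\{u_i(x_i),C/\dist(\cdot,\cC_i)\}$. Dilate about $x_i$ by the factor $u_i(x_i)$. The limit solves $K_g=1$ on $\RR^n$ minus at most one point, the limit of $\cC_i$. If that point is present, the solution is not radial about it, because $L>1$. So the limit is a bubble whose center is not a limit of critical points.

Project stereographically from a fixed point outside $\Crit(\hat K)\cup\{x_\infty\}$, and translate the center of the bubble to the origin. We obtain $\delta\to0$ such that $\delta u(\delta\,\cdot)\to U$ locally uniformly away from the limit of $\cC_i/\delta$, and
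\begin{equation}\label{high}
u\le C\max\Big\{\frac1\delta,\frac1{\dist(\cdot,\cC_i)}\Big\}\ \text{ on }\Sn,\qquad |v|\ge\frac\delta C,\quad\text{where }v:=\nabla\hat K_i(0).
\end{equation}

\noindent{\it Step 2: Scales at which no other bubble is felt.}
Let $\delta\ll\rho\le1$, define $W_i$ by \eqref{W} with $\alpha=2\delta$, and suppose that $W_i\to1$ in $L^1_{loc}$. We claim:
\begin{enumerate}[(a)]
\item $W_i\to1$ locally uniformly away from the limit of $\cC_i$ in the variable $Y$;
\item if $e\in\cC_i$ and $|e|\approx\rho$, then $\int_{B_{c\rho}(e)}|\nabla\hat K_i|u^n\,dy=o(\delta)$ for small fixed $c>0$.
\end{enumerate}

Put $\vartheta=\delta/\rho$. In the variable $Y$ the conformal factor is $\tilde u=2\vartheta/W_i$. Let $D(Y)=\min\{1,\dist(Y,\cC_i)\}$. If $\rho\to0$, then $Y=0$ is a limit of critical points, and we consider only compact sets which avoid it. On compact sets, \eqref{high} gives $\tilde u\le C\max\{1/\vartheta,1/D\}$. We first show that, for each fixed $\theta\in(0,1)$,
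\begin{equation}\label{small}
D\tilde u\to0\quad\text{locally uniformly on }\{D\ge\theta\vartheta\}.
\end{equation}
Otherwise $D\tilde u\ge1/C$ at some points $Y_i$ of this set. Let $r=D(Y_i)/2$, let $Y'$ maximize $(r-|Y-Y_i|)\tilde u(Y)$, and put $s=\min\{1/\tilde u(Y'),(r-|Y'-Y_i|)/2\}$. Then $s\tilde u(Y')\approx1$ and $\tilde u\le2/s$ on $B_s(Y')$. Since $\tilde u(Y')\le C/\vartheta$, we have $\vartheta/C\le s\le1$. The Harnack inequality and \eqref{low} give $\tilde u\ge C^{-1}s/(s^2+|Y-Y'|^2)$. Thus $W_i\le C(\vartheta+|Y-Y'|^2)$, which contradicts $W_i\to1$. This proves \eqref{small}.

Claim (a) follows from \eqref{small} and the gradient estimate. For (b), let $Y_e$ correspond to $e$ and let $r=|Y-Y_e|$. We have $\tilde u\le C/r$ for $r\le\theta\vartheta$. By \eqref{small}, (a) and Lemma \ref{L:ann}, $\tilde u\le C(\theta\vartheta r^{-2}+\vartheta)$ for $r$ between $\theta\vartheta$ and a small constant, with $C$ independent of $\theta$. As $|\nabla\hat K_i|\le C\rho r$, the integral in (b) is at most $C\rho(\theta\vartheta+\vartheta^n)=C(\theta+o(1))\delta$. Since $\theta$ is arbitrary, (b) follows.

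\medskip\noindent{\it Step 3: Choice of a cut-off.}
Fix a large $R$. By Step 1 there are $\delta\ll a\ll a'\ll1$ such that $|y|^2u\le C\delta$ for $R\delta\le|y|\le a$, and $|y|^2u/(2\delta)\to1$ uniformly for $a\le|y|\le a'$. Let $\rho$ be the largest number in $[a',1]$ such that $|y|^2u\le4\delta$ for $a\le|y|\le\rho$. Apply Lemma \ref{L:neck} with $\alpha=2\delta$. There are three cases.
\begin{itemize}
\item If $W\not\equiv1$, put $\tilde\chi=\chi_\rho$.
\item If $W\equiv1$ and $\rho\approx1$, put $\tilde\chi\equiv1$.
\item If $W\equiv1$ and $\rho\to0$, then $|y|^2u=4\delta$ somewhere on $\partial B_\rho$. By (a), some $e\in\cC_i$ has $|e|/\rho\to1$. By (a) again, there are new radii $\rho\ll a\ll a'\ll1$ such that $|y|^2u/(2\delta)\to1$ uniformly for $2\rho\le|y|\le a'$. We repeat the construction with these radii.
\end{itemize}
At most one critical point tends to the origin, so the third case occurs at most once. We end with $\rho\gg\delta$ and $\tilde\chi$ such that $u\le C\delta|y|^{-2}$ on ${\rm supp}\,\tilde\chi\setminus B_{R\delta}$, except in finitely many balls which lie in $B_{C\rho}$ and to which (b) applies. Moreover,
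\begin{equation}\label{causal}
\Big|\int\tilde\chi\,\nabla\hat K_i\,u^n\,dy\Big|\le\frac C\rho\Big|\int\tilde\chi\,y\cdot\nabla\hat K_i\,u^n\,dy\Big| .
\end{equation}
In the first case this follows from \eqref{KW}, \eqref{flux} and $M(W)>0$. In the second case both sides vanish by \eqref{KW}.

\medskip\noindent{\it Step 4: The contradiction.}
We have $|\nabla\hat K_i|\le|v|+C|y|$. For $R'\ge R$, the region $|y|\ge R'\delta$ therefore contributes at most $(C/R'+o(1))|v|$ to the left side of \eqref{causal}. On $B_{R'\delta}$ write $\nabla\hat K_i=v+\nabla^2\hat K_i(0)y+o(\delta)$. The linear term integrates to zero against the bubble. By \eqref{high}, a ball of radius $\theta\delta$ about a critical point contributes $O(\theta\delta)$. Letting $i\to\infty$, $\theta\to0$ and $R'\to\infty$, we find that the left side is $(|\Sn|+o(1))|v|$. The same bounds show that the right side is at most $C\rho^{-1}(\delta|v|+\delta^2)+o(\delta)=o(|v|)$. This is a contradiction.
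\end{proof}

\subsection{Balancing conditions}

Near each $e\in\cC_i$ we use the chart centered at $e$ in which $g_0=(1+|y|^2/4)^{-2}|dy|^2$. We also write $e$ for the limit point. Fix $r_0>0$, depending only on $\Crit(\hat K)$, such that the balls $B_{2r_0}$ of these charts are disjoint. Let $V_i(r)=r\max_{\partial B_r}u_i$. We call a sequence $\delta\to0$ a \emph{peak} at $e$ if
\[
\delta u(\delta\,\cdot)\to K_\infty(e)^{-\frac1{2k}}U\quad\text{locally uniformly in }\RR^n\setminus\{0\}.
\]
For a peak we put $\alpha=2K_\infty(e)^{-1/2k}\delta$.

\begin{lemma}\label{L:bal}
\begin{enumerate}[(a)]
\item If $r\to0$ and $V_i(r)\ge1/C$, then there is a peak $\delta\approx r$.
\item Let $\delta$ be a peak and $\delta\ll\rho\le r_0$. Suppose that $|y|^2u\le C\delta$ for $\delta\le|y|\le\rho$, and that the limit $W$ of \eqref{W} is not identically $1$. Then $\Delta\hat K(e)<0$ and, for a constant $c_0(n,k)>0$,
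\begin{equation}\label{bal}
M(W)\Big(\frac\alpha\rho\Big)^d=(c_0+o(1))\,\eps\delta^2K_\infty(e)^{-\frac n{2k}}|\Delta\hat K(e)| .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Proposition \ref{P:loc}, $ru(r\,\cdot)$ converges on $\RR^n\setminus\{0\}$ to a solution $\tilde u$ of $K_g=K_\infty(e)$ with $K_\infty(e)^{1/2k}|y|\tilde u\le1$. A bubble with this bound is centered at the origin, so $\tilde u$ is radial. By \eqref{KW} and $u\le C/|y|$, we have $|\cF(X_0,\chi_r)|\le Cr^2$. Hence $H=0$, and $\tilde u$ is a multiple of a centered bubble.

(b) After rescaling by $\delta$, dominated convergence gives
\begin{equation}\label{mom}
\int\chi_\rho\,y\cdot\nabla K_i\,u^n\,dy=\eps\delta^2\Big(\frac{\Delta\hat K(e)}{nK_\infty(e)^{n/2k}}\int_{\RR^n}|y|^2U^n\,dy+o(1)\Big).
\end{equation}
Now apply \eqref{KW} and Lemma \ref{L:neck}, with $a/\delta\to\infty$ slowly.
\end{proof}

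By Proposition \ref{P:loc} and the Harnack inequality, $u_i$ converges away from $\Crit(\hat K)$ to a function $u_\infty$ which is either positive or identically zero.

\begin{proposition}\label{P:alt}
One of the following holds.
\begin{enumerate}[(I)]
\item $u_\infty$ is unbounded. Then (H1) holds, $d\ge5$ and $\int u_\infty^n=\infty$.
\item $u_\infty$ is a positive solution of \eqref{eq} on $\Sn$ with $K=K_\infty$. If (H1) holds and $\max u_i\to\infty$, then $d=4$ and, for some critical point $e$ and a constant $c_*(n,k)>0$,
\begin{equation}\label{d4}
\Delta K_\infty(e)+c_*u_\infty(e)^2K_\infty(e)^{1+\frac1k}=0 .
\end{equation}
\item $u_\infty\equiv0$. Then $\Crit_-(\hat K)$ has at least two points. Under (H2), $d\ge3$. Under (H1), $d=2$, and there are a non-empty set $S\subset\Crit_-(\hat K)$ and numbers $m_i\to0$ such that $u_i/m_i$ converges locally uniformly on $\Sn\setminus S$ to a positive function $\cG$. In the chart at each $e\in S$ we have $|y|^2\cG\to\alpha_e>0$ as $y\to0$, and
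\begin{equation}\label{d2}
M(W_e)=\frac{c_0r_0^2}4\,\frac{|\Delta K_\infty(e)|}{K_\infty(e)},\qquad\text{where } W_e(Y)=\frac{\alpha_e}{|y|^2\cG(y)},\quad y=\frac{r_0Y}{|Y|^2}.
\end{equation}
\end{enumerate}
\end{proposition}

For $k=1$, \eqref{d2} corresponds to the matrix condition in \cite{Li96}, and \eqref{d4} resembles the six-dimensional phenomenon in \cite{Dr}.

\begin{proof}
Let $\eta_0$ be given by Lemma \ref{L:ann}, and define $V_\infty$ from $u_\infty$.

\medskip\noindent{\it Case (I).} Let $u_\infty$ be unbounded near $e$. By Lemma \ref{L:ann}, $V_\infty>\eta_0$ at arbitrarily small radii. By Lemma \ref{L:bal}(a) and a diagonal argument, the rescalings of $u_\infty$ along any radii $r\to0$ with $V_\infty(r)\ge\eta_0/2$ subconverge to a multiple of a centered bubble. In particular the volume is infinite.

Take the scales $\delta'\to0$ of such bubbles, and a fixed $R$ with $V_\infty(\delta'/R)<\eta_0/4$. Let $r$ be the largest radius below $\delta'/R$ with $V_\infty(r)=\eta_0/2$. Then $r\ll\delta'$, and there is a bubble of scale $\delta\approx r$. Let $i\to\infty$ so fast that $\delta$ and $\delta'$ are peaks of $u_i$, that $V_i\le\eta_0$ on $[r,\delta'/R]$ and, under (H2), that $\eps\le\delta^{d/2}$. By Lemma \ref{L:ann} and \eqref{low}, $u\approx\delta|y|^{-2}+1/\delta'$ between the two peaks. With $\rho=(\delta\delta')^{1/2}$ we get $W\le C|Y|^2$, so \eqref{bal} gives
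\[
(\delta/\delta')^{d/2}\approx\eps\delta^2 .
\]
The left side is much larger than $\delta^{d/2}$. This excludes both (H2) and $d\le4$.

\medskip
Now let $u_\infty$ be bounded. Fix $r_1\le r_0$ with $V_\infty\le\eta_0/2$ on $(0,r_1]$ at every critical point, taking $r_1=r_0$ if $u_\infty\equiv0$. If $V_i\le\eta_0$ on $(0,r_1]$ at $e$, put $\delta_e=0$. Otherwise the largest $r\le r_1$ with $V_i(r)=\eta_0$ tends to zero and yields a peak $\delta_e$. Let $m=u_i(x_*)$ for a fixed non-critical point $x_*$. By the Harnack inequality, Lemma \ref{L:ann} and \eqref{low}, we have $u\approx m$ outside the balls $B_{r_1}$, and
\begin{equation}\label{outer}
u\approx\frac{\delta_e}{|y|^2}+m\quad\text{for }\delta_e\le|y|\le r_1,\qquad\delta_e\le Cm .
\end{equation}

\noindent{\it Case (II): $m\approx1$.} By \eqref{outer} and Lemma \ref{L:rem}, $u_\infty$ is a solution on $\Sn$. If $\max u_i\to\infty$, then some $\delta_e$ is positive. We apply \eqref{exact} with $\bar u=u_\infty(e)$, letting $a/\delta_e\to\infty$ and $b\to0$ slowly. Under (H1), \eqref{bal} becomes
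\[
M(W_*)\big(\alpha u_\infty(e)\big)^{d/2}=-(c_0+o(1))\,\delta_e^2K_\infty(e)^{-\frac n{2k}}\Delta K_\infty(e).
\]
This forces $d=4$ and \eqref{d4}.

\medskip\noindent{\it Case (III): $m\to0$.} Let $S=\{e:\delta_e\approx m\}$, so that $\delta_e=o(m)$ for $e\notin S$.

Suppose that $S$ is empty. On $\Sn$ let $\Psi=1+\sum_{e\in\cC_i}(1-x\cdot e)^{-\nu}$. Each term of the sum defines a flat metric, so $G(\Psi)\ge1$ by Lemma \ref{L:sum}. By \eqref{outer}, $z/\Psi\le C(r^{2\nu}+o(1))m^\nu$ on $\partial B_r$ in each chart, while $z/\Psi\approx m^\nu$ at $x_*$. For small fixed $r$, the function $z/\Psi$ thus has a local maximum outside these balls. As $u\to0$ there, this contradicts (C1).

If $e\notin S$ and $\delta_e>0$, put $\rho_e=(\delta_e/m)^{1/2}$. Then $W\le C|Y|^2$ by \eqref{outer}, so
\begin{equation}\label{minor}
(\delta_em)^{d/2}\approx\eps\delta_e^2 .
\end{equation}
For a fixed conformal field $X$, \eqref{KW} and \eqref{flux} then give
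\[
\Big|\int\chi_{\rho_e}X(K_i)\,dv_g\Big|\le\frac{C\eps\delta_e^2}{\rho_e}=o(\eps m^2).
\]
On the rest of the ball $B_{r_0}$ about $e$ we have $u\le Cm$.

Suppose that $S=\{e_1\}$, and let $X$ be the field $X_0$ of the chart at $e_1$. By the last estimate and \eqref{mom},
\[
0=\int_{\Sn}X(K_i)\,dv_g=\eps\delta_{e_1}^2\big(c\,\Delta\hat K(e_1)+o(1)\big)+O(\eps m^n)
\]
with $c>0$. This contradicts \eqref{nd}. Hence $S$ has at least two points.

For $e\in S$ we now apply Lemma \ref{L:bal}(b) with $\rho=r_0$. By \eqref{outer}, the limit $W$ tends to zero at the other points of $S$, so $W\not\equiv1$. Therefore $S\subset\Crit_-(\hat K)$ and $m^{d-2}\approx\eps$. This gives $d\ge3$ under (H2) and $d=2$ under (H1). In the latter case \eqref{minor} is impossible, so $\delta_e=0$ for $e\notin S$. Thus $u_i/m$ converges on $\Sn\setminus S$, and \eqref{bal} is \eqref{d2}.
\end{proof}

\subsection{Proof of Theorems \ref{T3} and \ref{T1}(a)}

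By (C1) with $\Psi=1$, every solution has $\max K^{1/k}u^2\ge1$. By the local estimates, an upper bound for $u$ therefore bounds $\|\ln u\|_{C^{2,\beta}}$. Theorem \ref{T3} now follows from Propositions \ref{P:loc} and \ref{P:alt} with $K_i=K$, together with Fatou's lemma.

\begin{proof}[Proof of Theorem \ref{T1}(a)]
Call a positive function $K\in C^3$ \emph{stable} if the solutions of \eqref{eq} are uniformly bounded for all functions in a $C^3$ neighborhood of $K$. We claim that stable functions are dense among the positive functions in the Sobolev space $H^s$, for all large $s$. Let $K$ satisfy \eqref{nd}. It is stable if $d\le0$, by \cite[Theorem 2.1]{LNW}, and if $d\in\{1,3\}$, by Proposition \ref{P:alt}.

Let $d=2$. We show that $K^t$ is stable for all but finitely many $t>0$. An unstable $K^t$ gives a pair $(S,\cG)$ as in case (III). It suffices to show that $t=t'$ if $K^t$ and $K^{t'}$ give the same set $S$. Multiply $\cG'$ by a constant so that $\alpha_e\le\alpha'_e$ on $S$, with equality at some $e_0$. This does not change the functions $W'_e$.

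Suppose that $\cG>\cG'$ somewhere. For small $\tau>0$, the quotient $\cG^\nu/((\cG')^\nu+\tau)$ then exceeds $1$ somewhere, while its limits at the points of $S$ are at most $1$. So $(u_i/m_i)^\nu/((u_i'/m_i')^\nu+\tau)$ has a local maximum in a fixed compact subset of $\Sn\setminus S$. There (C1) and Lemma \ref{L:sum} give $u_i^2\ge\tau/C$, contrary to $u_i\to0$. Hence $\cG\le\cG'$, so $W_{e_0}\ge W'_{e_0}$ and $M(W_{e_0})\le M(W'_{e_0})$. At a critical point $\Delta K^t/K^t=t\Delta K/K$, so \eqref{d2} gives $t\le t'$. By symmetry $t=t'$.

Let $d=4$. The map $u\mapsto K_g$, from admissible functions in $H^{s+2}$ to $H^s$, is Fredholm of index zero. Let $\Sigma$ be the set of pairs $(u,x)$ such that $\nabla^2K_g(x)$ is invertible and
\[
\nabla K_g(x)=0,\qquad\Delta K_g(x)+c_*u(x)^2K_g(x)^{1+\frac1k}=0 .
\]
These $n+1$ equations have independent differentials. Indeed, moving $x$ changes the first $n$ expressions arbitrarily. A variation of $u$ equal to $|y|^4$ near $x$ changes $K_g$ by $-a^{jl}\partial_{jl}|y|^4+O(|y|^3)$, with $(a^{jl})$ constant and positive definite. It therefore changes the last expression and not the others. So $\Sigma$ is a $C^1$ manifold, and $(u,x)\mapsto K_g$ is Fredholm of index $-1$ on it. By the Sard--Smale theorem \cite{Sm} its image is meagre. By Proposition \ref{P:alt}, every $K$ outside this image which satisfies \eqref{nd} is stable. The claim is proved.

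Finally, consider the stable functions which are regular values of $u\mapsto K_g$. Each of them has finitely many solutions. They form an open set in $C^3$ by compactness, and a dense set in every $H^s$ by the claim and the Sard--Smale theorem. Hence the smooth ones are open and dense in $C^\infty_+$.
\end{proof}

\section{Proof of Lemmas \ref{L:ann} and \ref{L:rem}}\label{S:max}

For a radial function $\Psi$, put $t=\ln r$ and $\xi=-\ln(r\Psi^{1/\nu})$. The Schouten tensor has the radial eigenvalue $e^{2\xi}(\ddot\xi-\frac12(1-\dot\xi^2))$ and the tangential eigenvalue $\frac12e^{2\xi}(1-\dot\xi^2)$. So $\Psi$ is admissible if $1-\dot\xi^2>0$ and $\ddot\xi+\nu(1-\dot\xi^2)>0$, and then
\begin{equation}\label{rad}
\frac{r^2G(\Psi)}\Psi=\Big[\frac{2k}n(1-\dot\xi^2)^{k-1}\big(\ddot\xi+\nu(1-\dot\xi^2)\big)\Big]^{1/k}.
\end{equation}
In particular $G(r^{-s})=c_sr^{-s-2}$ with $c_s>0$ for $0<s<2\nu$.

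\begin{proof}[Proof of Lemma \ref{L:ann}]
Let $A$ and $B$ be the maxima of $z$ on $\partial B_a$ and $\partial B_b$, and let
\[
\Psi_1=A(a/r)^{3\nu/2}+B(b/r)^{\nu/2}.
\]
By Lemma \ref{L:sum}, $G(\Psi_1)/\Psi_1\ge cr^{-2}>C_0u^2$ if $\eta_0$ is small. So $z\le\Psi_1$ by (C1). Since $A\le(\eta/a)^\nu$ and $B\le(\eta/b)^\nu$, it follows that
\[
(ru)^2\le C\eta^2\vartheta,\qquad\text{where }\vartheta=(a/r)^\kappa+(r/b)^\kappa,\quad\kappa=\min\{1,\nu\}.
\]
Let $\phi=\frac\eta\kappa\big((r/b)^\kappa-(a/r)^\kappa\big)$. Then $\dot\phi=\eta\vartheta$ and $|\ddot\phi|\le\nu\eta\vartheta$. The functions $r^{-2\nu}e^\phi$ and $e^{-\phi}$ have $\xi=\pm(t-\phi/\nu)$. For small $\eta$, both satisfy $\nu(1-\dot\xi^2)\ge\frac32\eta\vartheta$ and $|\ddot\xi|\le\eta\vartheta$. By \eqref{rad} and Lemma \ref{L:sum}, the function
\[
\Psi_2=e^{\eta/\kappa}\big(A(a/r)^{2\nu}e^\phi+Be^{-\phi}\big)
\]
satisfies $G(\Psi_2)/\Psi_2\ge c\eta\vartheta r^{-2}>C_0u^2$. As $|\phi|\le\eta/\kappa$, it dominates $z$ on the boundary. So $z\le\Psi_2$, which is the estimate. For the last assertion let $a\to0$ and note that $Aa^{2\nu}\le(\eta a)^\nu$.
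\end{proof}

\begin{proof}[Proof of Lemma \ref{L:rem}]
We first prove a comparison principle on a small ball $B_r$. Let $z_1,z_2$ be admissible outside a finite set $\{y_l\}\subset B_r$, with values in $[C_0^{-1},C_0]$. Suppose that, for some $\epsilon>0$,
\[
G(z_1)\le F(y,z_1)+\epsilon,\qquad G(z_2)\ge F(y,z_2)-\epsilon,\qquad z_1\le z_2+\epsilon\ \text{ on }\partial B_r .
\]
We claim that $z_1\le z_2+C\epsilon$ in $B_r$. Take $|y_*|=2r$ and $\Psi=|y-y_*|^{-\nu}+\tau\sum_l|y-y_l|^{-\nu}$ with $\tau>0$. Then $G(\Psi)\ge cr^{-2}\Psi$ in $B_r$. Suppose that $(z_1-z_2)/\Psi$ has a positive maximum $L$ at an interior point. This point is not one of the $y_l$, and there $G(z_1)\ge G(z_2+L\Psi)\ge G(z_2)+LG(\Psi)$. So $cr^{-2}L\Psi\le C_0L\Psi+2\epsilon$, and $L\Psi\le\epsilon$ at this point if $r$ is small. In all cases $L\le(3r)^\nu\epsilon$. Letting $\tau\to0$ proves the claim.

Near $\partial B_r$, the local estimates bound $z$ in $C^2$. Applying the claim to $z$ and $z(\cdot+h)$ with $\epsilon=C|h|$, we see that $z$ is Lipschitz. Next let $z_2=\frac12(z(\cdot+h)+z(\cdot-h))$. By Lemma \ref{L:sum} and the Lipschitz bound, $G(z_2)\ge F(y,z_2)-C|h|^2$. The claim gives $z\le z_2+C|h|^2$, that is, $\nabla^2z\ge-C$. Admissibility and \eqref{B} give $\Delta z\le C|\nabla z|^2/z\le C$. So $z\in C^{1,1}$. The equation is concave and, as $F\ge C_0^{-1}$, it is uniformly elliptic along $z$. The Evans--Krylov theorem \cite{CC} finishes the proof.
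\end{proof}

\section{Integral estimates and proof of Lemma \ref{L:neck}}\label{S:neck}

\noindent{\it Step 1: The limit.}
We have $g=(\alpha/\rho)^2W_i^{-2}|dY|^2$. The $(1,1)$ Schouten tensor of $W_i^{-2}|dY|^2$ is $W_ib_i$, where
\[
b_i=\nabla^2W_i-s_iI,\qquad s_i=\frac{|\nabla W_i|^2}{2W_i}.
\]
The eigenvalues of $b_i$ lie in $\Gamma_k$, so $W_i$ is $k$-convex. By \eqref{low}, $W_i\le1+o(1)$ for $|Y|\le\rho/a$. Hence a subsequence converges in $L^1_{loc}$ to a $k$-convex function $W$ with $0\le W\le1$. Lemma \ref{L:ann} gives
\begin{equation}\label{Wdec}
W^{-\nu}\le1+C|Y|^{-2\nu}\qquad\text{for }|Y|>1 .
\end{equation}
On $\{|Y|>1\}$ the functions $\ln W_i$ are locally bounded in $C^2$. So $W_i\to W$ in $C^1_{loc}$ there, and all minors of $\nabla^2W_i$ converge weakly to those of $\nabla^2W$. Define $b$ and $s$ from $W$. Since $\sigma_k(b_i)=O((\alpha/\rho)^{2k})$, the eigenvalues of $b$ lie in $\partial\Gamma_k$ almost everywhere in $\{|Y|>1\}$.

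\medskip\noindent{\it Step 2: The mass.}
Recall that $T_l(\nabla^2W)$ is divergence-free with trace $(n-l)\sigma_l(\nabla^2W)$, and is non-negative for $l<k$. For a test function $\psi$ which is constant near $\bar B_1$, integration by parts and passage to the limit give
\begin{align}
\int\psi\,d\mu_l[W]&=\frac1l\int(W-1)\langle T_{l-1}(\nabla^2W),\nabla^2\psi\rangle,\qquad1\le l\le k,\label{ibp1}\\
\int\langle T_k(\nabla^2W)Y,\nabla\psi\rangle&=-(n-k)\int\psi\,d\mu_k[W].\label{ibp2}
\end{align}
As $2\nu+2=n/k$, \eqref{Wdec} and \eqref{ibp1} yield $\mu_l(B_R)\le CR^{-n/k}\mu_{l-1}(B_{2R})$ for $R\ge2$. Thus
\begin{equation}\label{mu}
\mu_{k-1}[W](B_R)\le CR^{n/k},\qquad M(W)<\infty .
\end{equation}
We also have the expansion
\begin{equation}\label{exp}
\sigma_k(b+sI)=\sum_{j=0}^k\binom{n-k+j}js^j\sigma_{k-j}(b),
\end{equation}
in which all terms are non-negative, and likewise for $b_i$. If $M(W)=0$, it follows that $\nabla W_i\to0$ in $L^{2k}_{loc}(\RR^n)$, and so $W\equiv1$.

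Let $W\ge W'$ be continuous limits with $W\not\equiv1$. Then $W<1$ by the strong maximum principle. For $0<\theta<1$ and $\tau>0$, the function $\max\{\theta(W-1)-\tau,W'-1\}$ is $k$-convex. It equals $W'-1$ near infinity, so its total mass is $M(W')$ by \eqref{ibp1}. On any given ball it equals $\theta(W-1)-\tau$ once $\tau$ is small. Hence $\theta^kM(W)\le M(W')$, and we let $\theta\to1$.

\medskip\noindent{\it Step 3: The flux.}
The flux is homogeneous of degree $d$ in $u$, so the second estimate in \eqref{flux} follows from the $C^2$ bounds of Step 1. For the first, let $R\ge1$ and $\psi_R(Y)=1-\chi_{\rho/R}(y)$. This function equals $1$ on $B_{2R}$ and vanishes outside $B_{4R}$. Since $X_0=-Y\cdot\nabla_Y$, Step 1 gives
\[
\Big(\frac\rho\alpha\Big)^d\cF(X_0,\chi_{\rho/R})\to c_{n,k}J,\qquad J=\int W^{k-n}\langle T_k(b)Y,\nabla\psi_R\rangle\,dY .
\]
By \eqref{KW}, the fluxes for two values of $R$ differ by $O((\alpha/\rho)^n)$. So $J$ does not depend on $R$, and we compute it by letting $R\to\infty$.

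Let $\Omega=B_{4R}\setminus B_{2R}$. Then $\mu_k[W](\Omega)\to0$. Expanding $T_k(b+sI)$ in powers of $s$ and using \eqref{exp}, we obtain on $\Omega$
\begin{equation}\label{dom}
|T_k(\nabla^2W)-T_k(b)|+|\nabla W|^2\sigma_{k-1}(\nabla^2W)\le C\sigma_k(\nabla^2W).
\end{equation}
Put $\phi=W^{k-n}-1$, which is $O(R^{-2\nu})$ on $\Omega$. By \eqref{ibp2} and \eqref{dom},
\[
J=-(n-k)M(W)+\int\phi\,\langle T_k(\nabla^2W)Y,\nabla\psi_R\rangle+o(1).
\]
Write $T_k=\sigma_kI-T_{k-1}\nabla^2W$. The first term contributes $o(1)$ to the last integral. After an integration by parts, the second contributes $\int T_{k-1}^{jl}\,\partial_mW\,\partial_l(\phi Y^m\partial_j\psi_R)$. By \eqref{dom} and \eqref{mu}, this is bounded by
\[
C\int_\Omega\sigma_{k-1}(\nabla^2W)\big(|\nabla W|^2+R^{-4\nu-2}\big)\le C\mu_k[W](\Omega)+CR^{-2\nu}\to0 .
\]
Hence $J=-(n-k)M(W)$. \qed

\section{Proof of Theorems \ref{T1}(b), \ref{T2} and \ref{T4}}\label{S:ex}

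The main step is the following construction.

\begin{proposition}\label{P:ex}
Let $\hat K$ be smooth, let $e\in\Crit_-(\hat K)$ be non-degenerate, and let $K_0\in C^\infty_+$. Assume one of the following.
\begin{enumerate}[(A)]
\item $d\ge3$, there is a second non-degenerate point $e'\in\Crit_-(\hat K)$, and $K_0=1$ near $e$ and $e'$.
\item $K_0\equiv1$ and $h_{\hat K}$ has a non-degenerate critical point.
\end{enumerate}
Then there is $\eps_0>0$ such that \eqref{eq} is solvable for $K=K_0+\eps\hat K'$ whenever $0<\eps<\eps_0$, $\hat K'$ is smooth and $\|\hat K'-\hat K\|_{C^2}<\eps_0$. If $d\ge5$, each such $K$ has solutions of arbitrarily large volume.
\end{proposition}

The non-degenerate critical points persist for $\hat K'$. Choose a conformal chart, depending continuously on $\hat K'$, in which $e=0$. In case (A) we arrange that $e'=\infty$. In case (B) we arrange that the critical point of $h=h_{\hat K'}$ is the bubble $U$, and we regard $h$ as a function of the center and the scale.

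We look for a solution with $N+1$ bubbles. If $d\ge5$, then $N\ge1$ is arbitrary. We also allow $N=1$ in case (A) and $N=0$ in case (B) for every $d$ occurring there. Below, limits are taken along arbitrary sequences with $\eps\to0$ and $\hat K'\to\hat K$ in $C^2$. The number $N$, the index $j$ and all other parameters may vary along the sequence. \emph{All estimates are therefore uniform in $N$.}

\subsection{The configurations}

For $1\le j\le N$, let $U_j$ be the bubble with scale $\delta_j$ and center $\delta_j\xi_j$, and put $\ell_j=\delta_j$. In case (B), define $U_0$ and $\ell_0$ in the same way. In case (A), let $U_0$ be the conformal factor of the metric which, in the inverted chart $y/|y|^2$, is the bubble with scale $\delta_0$ and center $\delta_0\xi_0$; put $\ell_0=1/\delta_0$.

Let $\mathcal J=\{0,\dots,N\}$ in case (A) and $\mathcal J=\{1,\dots,N\}$ in case (B). For $j\in\mathcal J$ define $\tau_j$ by
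\begin{equation}\label{tau}
\Big(\frac{\ell_j}{\ell_{j-1}}\Big)^{d/2}=e^{\tau_j}\eps\delta_j^2\quad(j\ge1),\qquad\quad
\Big(\frac{\ell_1}{\ell_0}\Big)^{d/2}=e^{\tau_0}\eps\delta_0^2\quad\text{in case (A)}.
\end{equation}
These are linear equations for the $\ln\delta_j$, $j\in\mathcal J$. The system is triangular with diagonal entries $d/2-2$, apart from a $2\times2$ block of determinant $4-2d$ in case (A). So it is invertible for the values of $N$ that we allow.

Let $\cD$ be the set of parameters $q$ with $|\xi_j|\le\frac14$ and $|\tau_j|\le\bar\tau$ for $j\in\mathcal J$. In case (B) we also require that $(\delta_0\xi_0,\delta_0)$ lie in a small fixed ball about $(0,1)$ which contains no other critical point of $h$. The constant $\bar\tau$ is fixed below in terms of $n,k$ and $\hat K$.

In case (A), \eqref{tau} gives $\delta_0\approx\delta_1\approx\eps^{1/(d-2)}$. All the remaining relations read $(\delta_j/\delta_{j-1})^{(d-4)/2}\approx\eps\delta_{j-1}^2$. By induction, $\max_j\ell_j/\ell_{j-1}\to0$. Put $Z_j=U_j^\nu$ and $Z=\sum_jZ_j$. Then $G(Z_j)=Z_j^p$, and summing geometric series gives $Z\le C\max_jZ_j$.

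The variable $Y=y/\delta_j-\xi_j$, with $y$ inverted for $j=0$ in case (A), identifies the $j$-th bubble with $(\Sn,g_0)$. We call this the \emph{$j$-th frame}, and we view $f_j=z/Z_j$ as a function on this copy of $\Sn$. Away from the two points $Y=-\xi_j$ and $Y=\infty$, we have $K\to1$ and $Z/Z_j\to1$ in $C^2_{loc}$.

Fix a smooth function $\varphi\ge0$ on $\Sn$ with integral one, which is even, depends only on $|Y|$, and is supported in $\{\frac12<|Y|<2\}$. Let $\zeta(x)=\varphi(x)x\in\RR^{n+1}$, and let $\zeta_j$ be this function in the $j$-th frame. The $\zeta_j$ have disjoint supports.

\subsection{An auxiliary problem}

For $q\in\cD$ we introduce unknowns $\omega_j\in\RR$ and $\Lambda_j\in\RR^{n+1}$, $0\le j\le N$. We consider admissible solutions on $\Sn$ of
\begin{gather}
G(z)=(1-s)\Big(K^{1/k}+\sum_j\Lambda_j\cdot\zeta_j\Big)z^p+s\sum_j\big(\omega_j^p+\Lambda_j\cdot\zeta_j\big)Z_j^p,\label{E1}\\
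(1-\theta)\Big(\int_{\Sn}\varphi f_j-\omega_j\Big)+\theta(\omega_j-1)=0,\qquad(1-\theta)\int_{\Sn}\zeta f_j+\theta\Lambda_j=0 .\label{E2}
\end{gather}
Here $s,\theta\in[0,1]$, and either $\theta=0$ or $s=1$. We work in the region
\begin{equation}\label{O}
(1-\eta)\max_jZ_j\le z\le(1+\eta)Z,\qquad|\omega_j-1|\le\eta,\qquad|\Lambda_j|\le\eta .
\end{equation}

\begin{lemma}\label{L:aux}
There is $\eta=\eta(n,k)>0$ such that solutions of \eqref{E1}--\eqref{O} satisfy $z/Z\to1$, $\omega_j\to1$ and $\Lambda_j\to0$ uniformly. In particular, all inequalities in \eqref{O} are strict when $\eps_0$ is small.
\end{lemma}

\begin{proof}
By the local estimates, $(f_j,\omega_j,\Lambda_j)$ subconverges, away from two points of the $j$-th frame, to a solution of
\begin{equation}\label{lim}
G(f)=(1-s)(1+\Lambda\cdot\zeta)f^p+s(\omega^p+\Lambda\cdot\zeta)
\end{equation}
and \eqref{E2}, with $|f-1|\le\eta$. By Lemma \ref{L:rem}, $f$ is bounded in $C^{2,\beta}(\Sn)$ independently of $\eta$. So it is close to $1$ in $C^{2,\beta/2}$ when $\eta$ is small.

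We claim that the linearization of \eqref{lim} and \eqref{E2} at $(1,1,0)$ is invertible. It has index zero, so we consider an element $(\dot f,\dot\omega,\dot\Lambda)$ of its kernel. Then
\[
\big(\mathcal L-(1-s)p\big)\dot f=sp\,\dot\omega+\dot\Lambda\cdot\zeta,\qquad\mathcal L=1-\frac{p-1}n\Delta .
\]
The operator $\mathcal L$ equals $1$ on constants and $p$ on linear functions, and its other eigenvalues exceed $p$. Since $\zeta$ is odd, the even part of $\dot f$ is a constant $c$, with $(1-(1-s)p)c=sp\,\dot\omega$. Let $f_o$ be the odd part.

If $\theta=0$, then $c=\dot\omega$, so both vanish. Also $\int\zeta f_o=0$. Testing the equation with $f_o$ shows that $f_o$ is linear. Then $\int\zeta f_o=0$ gives $f_o=0$, and so $\dot\Lambda=0$.

If $s=1$, then $c=p\dot\omega$ and $f_o=\mathcal L^{-1}(\dot\Lambda\cdot\zeta)$. The constraints become
\[
\big((1-\theta)(p-1)+\theta\big)\dot\omega=0,\qquad(1-\theta)\int\zeta\,\mathcal L^{-1}(\dot\Lambda\cdot\zeta)+\theta\dot\Lambda=0 .
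\]
As $\mathcal L$ is positive, everything vanishes. This proves the claim.

The parameters $(s,\theta)$ range over a compact set. By the inverse function theorem, $(f,\omega,\Lambda)=(1,1,0)$ if $\eta$ is small. Since the sequence of indices $j$ was arbitrary, we can let $R\to\infty$ so slowly that $z/Z\to1$ uniformly on all the annuli $\{\ell_j/R\le|y|\le R\ell_j\}$. By \eqref{O}, we have $G(z)\le Cz^p$ everywhere, and $|y|u\to0$ outside these annuli. On $\{R\ell_j\le|y|\le\ell_{j-1}/R\}$, \eqref{exact} gives
\begin{equation}\label{neckj}
z=(1+o(1))\big((2\delta_j)^\nu|y|^{-2\nu}+Z_{j-1}(0)\big)=(1+o(1))Z .
\end{equation}
On the ball $\{|y|\le\ell_N/R\}$ we use the last part of Lemma \ref{L:ann} and (C2). After inversion, the same applies to $\{|y|\ge R\ell_0\}$.
\end{proof}

\subsection{The multipliers}

Write $\Lambda_j=(\Lambda_j',\Lambda_j'')\in\RR^n\times\RR$. For $j\ge1$ let $H_j$ be the Hessian of $\hat K$ at $e$. In case (A) let $H_0$ be its Hessian at $e'$ in the inverted chart. These matrices are invertible and have negative trace.

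\begin{lemma}\label{L:mult}
Let $s=\theta=0$. Solutions of \eqref{E1}--\eqref{O} satisfy, for $j\in\mathcal J$,
\[
\Lambda_j'=\eps\delta_j^2\big(-c_1H_j\xi_j+o(1)\big),\qquad
\Lambda_j''=\eps\delta_j^2\big(c_2|{\rm tr}\,H_j|-\gamma_je^{\tau_j}+o(1)\big).
\]
Here $c_1$, $c_2$ and $\gamma_j$ lie between positive constants depending only on $n$ and $k$. In case (B), $\Lambda_0=\eps(-\delta_0D\nabla h+o(1))$ for a fixed positive diagonal matrix $D$.
\end{lemma}

\begin{proof}
The metric has $K_g=(K^{1/k}+\sum\Lambda_j\cdot\zeta_j)^k$. For $1\le j\le N$ let $\rho_j=(2\delta_j/U_{j-1}(0))^{1/2}$ and $\chi^j=\chi_{\rho_j}$. Put $\chi^0=1$ and $\chi^{N+1}=0$. Note that $1\le\ell_{j-1}U_{j-1}(0)\le2$. By \eqref{neckj}, Lemma \ref{L:neck} applies with $W=W_*$. Together with \eqref{tau} it gives
\begin{equation}\label{fj}
\cF(X_0,\chi^j)=-(\gamma_j'+o(1))e^{\tau_j}\eps\delta_j^2,\qquad|\cF(X,\chi^j)|\le\frac{C\eps\delta_j^2}{\rho_j}\sup_{B_{\rho_j}}|X|,
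\end{equation}
where $\gamma_j'$ lies between positive constants depending only on $n$ and $k$.

In the $j$-th frame take $X_l=\partial_{Y_l}$ for $1\le l\le n$ and $X_{n+1}=Y\cdot\nabla_Y$. Then ${\rm div}_{g_0}X_l=-nx_l$, so the matrix $\int X_l(\zeta^m)\,dv_{g_0}=n\int\varphi x_lx_m\,dv_{g_0}$ is diagonal and positive. By Lemma \ref{L:aux} and \eqref{KW}, there are constants $b_l>0$ such that
\begin{equation}\label{id}
b_l\Lambda_j^l+o(|\Lambda_j|)=\cF(X_l,\chi^j)-\cF(X_l,\chi^{j+1})-\int(\chi^j-\chi^{j+1})X_l(K)\,dv_g .
\end{equation}

Let $j\ge1$. Then $X_l=\delta_j\partial_{y_l}$ for $l\le n$, and $X_{n+1}=X_0-\delta_j\xi_j\cdot\nabla$. Since $\delta_j\ll\rho_j$, the first flux in \eqref{id} is $o(\eps\delta_j^2)$ for $l\le n$, and is $\cF(X_0,\chi^j)+o(\eps\delta_j^2)$ for $l=n+1$. The second flux is at most
\[
C\eps\delta_{j+1}^2\frac{\delta_j}{\rho_{j+1}}\le C\eps\delta_{j+1}^{3/2}\delta_j^{1/2}=o(\eps\delta_j^2).
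\]
On the support of $\chi^j-\chi^{j+1}$ we have $u\le CU_j$. By dominated convergence, $\eps\hat K'$ contributes to the last integral
\[
\eps\delta_j^2\big(|\Sn|(H_j\xi_j)_l+o(1)\big)\quad(l\le n),\qquad
\eps\delta_j^2\Big(\frac{{\rm tr}\,H_j}n\int|Y|^2U^n+o(1)\Big)\quad(l=n+1).
\]
The function $K_0$ is constant on this support, except when $j=1$ in case (A). There it contributes $O(\delta_1^n)$, which is negligible because $\eps\delta_1^2\approx\delta_1^d$. This proves the formulas for $j\ge1$.

For $j=0$ in case (A) we argue in the same way in the inverted chart. Inversion replaces $X_0$ by $-X_0$ and the cut-off is $1-\chi^1$, so the flux of the dilation is unchanged. Also $e^{\tau_1}\delta_1^2=e^{\tau_0}\delta_0^2$. For $j=0$ in case (B), the fluxes are $O(\eps\delta_1^{3/2})$, or zero if $N=0$. The integrals in \eqref{id} are the components of $\eps(|\Sn|\delta_0\nabla h+o(1))$.
\end{proof}

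\subsection{The degree argument}

\begin{proof}[Proof of Proposition \ref{P:ex}]
For each positive $f\in C^{2,\beta}(\Sn)$, the equation $G(z)=f$ has a unique admissible solution $z=\mathcal S(f)\in C^{4,\beta}$. Indeed, (C1) shows that $G(z_1)\le G(z_2)$ implies $z_1\le z_2$. This gives uniqueness and $\min f\le z\le\max f$, and the local estimates give higher bounds. By homogeneity, the linearized operator maps $z$ to $f>0$, so it satisfies the maximum principle and is invertible. Existence follows by the continuity method. The map $\mathcal S$ is compact in $C^{2,\beta}$ on bounded sets of functions with a positive lower bound.

Write \eqref{E1} as $z=\mathcal S(\cdots)$. Define a map $\Phi$ on $\cD$ with components
\[
\Phi_j=(-H_j\xi_j,-\tau_j)\quad(j\in\mathcal J),\qquad\Phi_0=-\nabla h\quad\text{in case (B)}.
\]
It has a single zero $q_*$, which is interior and non-degenerate. To \eqref{E1} and \eqref{E2} we add the equation
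\begin{equation}\label{E3}
(1-t)\Lambda+t\Phi(q)=0 .
\end{equation}
We obtain a system of Leray--Schauder type for $(z,\omega,\Lambda,q)$ on the set given by \eqref{O} and $q\in\cD$. For fixed $K$ and $N$ its solutions are bounded in $C^{2,\beta}$, so we may restrict $z$ to a large ball of that space.

Start from $t=s=\theta=0$. Increase first $t$, then $s$, then $\theta$ to $1$. By Lemma \ref{L:aux}, no solution meets the boundary of \eqref{O}. Choose $\bar\tau$ so large that
\[
2\gamma_je^{-\bar\tau}<c_2|{\rm tr}\,H_j|<\tfrac12\gamma_je^{\bar\tau}
\]
for all possible values of $\gamma_j$. During the first stage, Lemma \ref{L:mult} shows that $\Lambda_j''\tau_j<0$ if $|\tau_j|=\bar\tau$, and that $\Lambda_j'\cdot H_j\xi_j<0$ if $|\xi_j|=\frac14$. In case (B) it also gives $\Lambda_0\cdot\nabla h<0$ on the boundary of the small ball. So \eqref{E3} cannot hold with $q\in\partial\cD$. During the other two stages $q=q_*$. The degree is therefore constant along the homotopy.

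At the end, the finite-dimensional equations are $\omega_j=1$, $\Lambda_j=0$ and $\Phi(q)=0$. The remaining equation then reads $z=\mathcal S(\sum Z_j^p)$, and its right side does not depend on $z$. By comparison and Lemma \ref{L:sum}, this function lies between $\max Z_j$ and $Z$. Hence the degree is $\pm1$.

We conclude that there is a solution with $t=s=\theta=0$. It has $\Lambda=0$, so it solves \eqref{eq}. By \eqref{O} its volume is at least $(N+1)/C$. The number $\eps_0$ does not depend on $N$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(b)]
Let $K\in C^\infty_+$. By scaling we may assume that $\max K=1$, attained at the origin of a chart. The function $K_0=1+(1-\chi_r)(K-1)$ equals $1$ near the origin, and $\|K_0-K\|_{C^{1,\beta}}=O(r^{1-\beta})$. Choose $\hat K$ with two non-degenerate local maxima in $B_{r/4}$. Proposition \ref{P:ex}(A) gives $C^2$-open sets, arbitrarily close to $K_0$, of functions with solutions of arbitrarily large volume. The union of all these sets has the required properties.
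\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
A maximum point of $\hat K$ belongs to $\Crit_-(\hat K)$. So Proposition \ref{P:ex} shows that each of (i) and (ii) gives a solution for small $\eps$, and infinitely many if $d\ge5$.

Conversely, suppose that there are solutions along a sequence $\eps_i\to0$. Apply Proposition \ref{P:alt} under (H2). Case (I) does not occur, and case (III) gives (ii). In case (II), $u_\infty^2g_0$ is a round metric. By Proposition \ref{P:loc}, $|\nabla\hat K|u_i^n\le C\dist(\cdot,\Crit(\hat K))^{1-n}$, which is integrable. We may therefore pass to the limit in \eqref{KW} and obtain $\int X(\hat K)u_\infty^n\,dv_{g_0}=0$ for all conformal fields $X$. This says that $u_\infty$ corresponds to a critical point of $h_{\hat K}$, which is (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
In case (B) with $N=0$, the proof of Proposition \ref{P:ex} makes no use of the point $e$. It needs only the following properties of the smooth functions $K=1+\eps\hat K_\eps$:
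\begin{itemize}
\item they lie between fixed positive constants;
\item in the chart, $|\nabla\hat K_\eps|\le C$ on $\RR^n$ and $\hat K_\eps\to\hat K$ in $C^2_{loc}(\RR^n)$;
\item $h_{\hat K}$ has a non-degenerate critical point.
\end{itemize}
Indeed, Lemma \ref{L:aux} uses only the bounds on $K$ near infinity, and the gradient bound suffices for dominated convergence in \eqref{id}.

We first find a compactly supported diffeomorphism $\Theta$ of $\RR^n$ whose first component $\hat K=\Theta_1$ has the third property. The idea is that of \cite{KW}. Let $P$ be an invertible trace-free symmetric matrix of size $n+1$, and $f(x)=x\cdot Px$. Then $h_f(\xi)=c\,\xi\cdot P\xi+O(|\xi|^3)$ with $c>0$. So it suffices to make $\Theta_1$ close to $f$ in $L^1(\Sn)$. Take a large ball $B_R$, and finitely many small disjoint closed cubes which fill it up to a set of very small measure. A diffeomorphism supported in $B_R$ can send each cube to a tiny set on which $y_1$ is close to the values of $f$ on that cube. Since $\int_{|y|>R}(1+|y|)U^n\to0$ as $R\to\infty$, this gives the approximation.

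Now let $K\in C^\infty_+$. We may assume that it is not constant. After scaling and composing with a diffeomorphism, $K=1+y_1$ near the origin of a chart. Let $\psi_\eps(y)=\eps\Theta(y/\eps)$. In the variable $y/\eps$, the functions $K\circ\psi_\eps$ have the three properties, with $\hat K=\Theta_1$. So \eqref{eq} is solvable for $K\circ\psi_\eps$ when $\eps$ is small.
\end{proof}

\appendix
\section{Superposition for the conformal Hessian}

In a chart, the $(1,1)$ Schouten tensor of $w^{-2}|dy|^2$ is $w\nabla^2w-\frac12|\nabla w|^2I$. With $w=z^{-1/\nu}$ it equals $\nu^{-1}z^{-p}B[z]$, where
\begin{equation}\label{B}
B[z]=-\nabla^2z-\frac{Q(\nabla z)}{(n-2k)z},\qquad Q(v)=k|v|^2I-n\,v\otimes v .
\end{equation}
Thus $G(z)$ is a positive constant multiple of $\sigma_k^{1/k}(B[z])$. The eigenvalues of $Q(v)$ are $|v|^2(k-n,k,\dots,k)$, and
\[
\sigma_l(k-n,k,\dots,k)=k^{l-1}\binom nl(k-l).
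\]
So they lie in $\partial\Gamma_k$.

\begin{proof}[Proof of Lemma \ref{L:sum}]
The statement is conformally invariant, so we work in a chart. Since $Q$ is quadratic,
\begin{equation}\label{add}
B[z_1+z_2]=B[z_1]+B[z_2]+\frac{z_1z_2}{(n-2k)(z_1+z_2)}\,Q\Big(\frac{\nabla z_1}{z_1}-\frac{\nabla z_2}{z_2}\Big).
\end{equation}
The symmetric matrices with eigenvalues in $\bar\Gamma_k$ form a convex cone, on which $\sigma_k^{1/k}$ is superadditive. The lemma follows.
\end{proof}

If $z/\Psi$ has a local maximum with value $L$, then \eqref{B} gives $B[z]\ge LB[\Psi]$ at that point. This proves (C1). For $\Psi=A|y-y_0|^{-2\nu}+B$, both summands define flat metrics, so \eqref{add} shows that the eigenvalues of $B[\Psi]$ lie in $\partial\Gamma_k$. At a local minimum of $z/\Psi$ we would have $LB[\Psi]\ge B[z]$, which would place them in $\Gamma_k$. This proves (C2).

\end{document}
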